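\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{rmk}[lemma]{Remark}

\def\mes{\operatorname{mes}}
\def\dist{\operatorname{dist}}
\def\spec{\operatorname{spec}}
\def\rank{\operatorname{rank}}
\def\Ran{\operatorname{Ran}}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\A{\mathcal A}
\def\N{\mathcal N}

\begin{document}

\title{Pure point spectrum for an arbitrary number\\ of Diophantine frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Schr\"odinger operators on $\Z$ whose potential is a real-analytic function sampled along a shift of a torus of any dimension. We prove that, for every Diophantine shift and almost every phase, the spectrum is pure point wherever the Lyapunov exponent is positive. The eigenfunctions decay at least as fast as $\exp(-|x|^{1-o(1)})$.

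No frequencies are eliminated, and the potential need not be large or generic. The theorem of Bourgain and Goldstein applies outside a non-explicit null set of frequencies, while the recent theorem of Ge and Jitomirskaya covers all Diophantine shifts of the circle.
\end{abstract}

\section{Introduction}

\paragraph{Background} Let $k\ge1$, let $v:\T^k\to\R$ be real-analytic, and consider the operators
\begin{equation}\label{eq:H}
(H_\theta\psi)(x)=\psi(x+1)+\psi(x-1)+v(\theta+x\alpha)\psi(x)~,\qquad \theta\in\T^k~,
\end{equation}
on $\ell_2(\Z)$. The frequency $\alpha\in\R^k$ is called Diophantine if $\dist(m\cdot\alpha,\Z)\ge\tau|m|^{-\kappa}$ for some $\tau,\kappa>0$ and all $m\in\Z^k\setminus\{0\}$. We denote the Lyapunov exponent by $L(E)$ and the integrated density of states by $\N(E)$.

Bourgain and Goldstein \cite{BG} proved that positivity of $L$ implies Anderson localisation for almost every $\alpha$. See \cite{Bbook} for $k\ge3$, and Goldstein--Schlag--Voda \cite{GSV1} for a finite-volume version. These proofs exclude double resonances by removing a set of frequencies which depends on $v$, so they do not apply to any prescribed $\alpha$. The expectation that the Diophantine condition alone suffices, for almost every phase, goes back to the work of Jitomirskaya \cite{J} on the almost Mathieu operator; the history is discussed in \cite{GJ}.

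For $k=1$ this is now known. At large coupling, Eliasson \cite{El} proved that the spectrum is pure point, and exponential decay was obtained in \cite{CSZ,LWYZ}. Ge and Jitomirskaya \cite{GJ} proved localisation in the whole region $L>0$. Their proof uses a feature of the circle: at a given energy there are only finitely many resonant phases modulo $\alpha\Z$.

For $k\ge2$ the resonant phases form a hypersurface, and the standard bound on the number of resonances along an orbit is merely sublinear. Generic potentials at large coupling were studied by Chulaevsky and Sinai \cite{CS}. We are not aware of a published result for general $v$ and prescribed $\alpha$ under the sole assumption $L>0$.

\paragraph{The main result}

\begin{thm}\label{thm}
Let $k\ge1$, let $v:\T^k\to\R$ be real-analytic, and let $\alpha$ be Diophantine. For almost every $\theta$, the spectrum of $H_\theta$ in $\{E: L(E)>0\}$ is pure point, and each of the corresponding eigenfunctions satisfies
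\begin{equation}\label{eq:decay}
|\psi(x)|\le \exp\left(-|x|^{1-o(1)}\right)~,\qquad |x|\to\infty~.
\end{equation}
\end{thm}

Bourgain \cite{Bpos} showed that for $v=\lambda v_0$, with $v_0$ analytic and non-constant, $L$ is positive at all energies once $\lambda$ exceeds a threshold independent of $\alpha$. This gives

\begin{cor}
If $v=\lambda v_0$ and $\lambda>\lambda_0(v_0)$, then for every Diophantine $\alpha$ and almost every $\theta$ the operator $H_\theta$ has an orthonormal basis of eigenfunctions satisfying (\ref{eq:decay}).
\end{cor}

\begin{rmk}
The theorem determines the spectral type, but it does not assert exponential decay. For $k=1$ the conclusion of \cite{GJ} is stronger.
\end{rmk}

\paragraph{Outline of the proof} In Section~\ref{s:germs} we attach to a typical pair $(\theta,E)$ a germ $f$, which is the limit of the Taylor series of finite-volume eigenvalues viewed as functions of the phase. At a typical phase, an eigenvalue which resonates with $E$ has a germ close to $f$. A volume argument (Section~\ref{s:rigid}) shows that boundedly many eigenvalues take part in a resonance, and that they are translates of one function. Their splittings are therefore nearly independent of the phase. The tunnelling amplitude between two resonant sites, in contrast, becomes large when an eigenvalue located between them passes by. Tunnelling can never much exceed the splitting, so at the original phase it is far smaller than the splitting, and the eigenfunction does not spread (Section~\ref{s:proof}).

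The volume argument meets an obstacle if $f$ is constant along a subspace which is extremely well approximated by vectors from $\alpha\Z+\Z^k$. Section~\ref{s:flat} shows that this does not happen.

We rely on the estimates of Goldstein and Schlag \cite{GS1,GS2}. The idea of testing two parallel eigenvalues against a third one appears, for $k=1$, in \cite{GJ}, where it is implemented through level repulsion. Passing from a bound on the number of resonances to a resonance-free annulus is a device used in \cite{GSV1,HSY}. Subharmonicity and Boole's identity were combined to discard small exceptional sets by Shamis and Sodin \cite{SS}.

\section{Germs of eigenvalues}\label{s:germs}

\paragraph{Known estimates} The set $\{L>0\}$ is open. We fix a compact interval $\mathcal I$ in it, and consider only energies in a small complex neighbourhood of $\mathcal I$. The ends of $\mathcal I$ play no role, since $\mathcal I$ can be enlarged.

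For an interval $I\subset\Z$, let $H_I=H_I(\theta)$ be the Dirichlet restriction, $P_I=\det(H_I-E)$ and $G_I=(H_I-E)^{-1}$. A \emph{$\delta$-quasimode at $E$} is a vector with $\|(H-E)\xi\|\le\delta\|\xi\|$. We use the following results of \cite{GS1,GS2,GSV1}, collected in \cite[Section 2]{GSV2}. There is $\sigma>0$ such that, for all $I$ and all $\theta$ in a complex strip,
\begin{equation}\label{eq:up}
\log|P_I(\theta,E)|\le |I|\,(L(E)+C|\Im\theta|)+C|I|^{1-\sigma}~,
\end{equation}
while for long $I$ and real $\theta$
\begin{gather}
\mes\left\{\theta:\ \log|P_I(\theta,E)|<|I|L(E)-|I|^{1-\sigma}\right\}\le e^{-|I|^\sigma}~,\label{eq:ldt}\\
\dist(E,\spec H_I(\theta))\ge e^{-|I|^\sigma}\ \Longrightarrow\ \log|P_I(\theta,E)|\ge|I|L(E)-|I|^{1-\sigma}~.\label{eq:spec}
\end{gather}
Call $I$ \emph{regular} if $\log|P_I|\ge0.99|I|L(E)$. By Cramer's rule and (\ref{eq:up}), a long regular interval has $|G_I(x,y)|\le e^{-c|I|}$ for $|x-y|\ge|I|/20$, provided that $\Im\theta$ is small. Thus a solution is smaller inside such an interval than at its ends by a factor $e^{-c|I|}$.

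Comparing factors gives one more bound. If $\theta$ is real, $|\Im E|\le1/n$, and $\lambda_1,\dots,\lambda_q$ are some of the eigenvalues of $H_I$, then
\begin{equation}\label{eq:factors}
|P_I(\theta,E)|\le|P_I(\theta,\Re E+i/n)|\,\prod_{j\le q}n|\lambda_j-E|~.
\end{equation}

\paragraph{Generic phases}

\begin{lemma}\label{l:boole}
Let $g$ be holomorphic with $|g|\le1$ in the ball $|z|<10k$ of $\mathbb C^k$, and let $M\ge1$, $0<r<1$. For $\theta\in[0,1]^k$ outside a set of measure $CM^{k+1}r$,
\begin{equation}\label{eq:stable}
|g(\theta+z)-g(\theta)|\le\frac{|z|}r\left(|g(\theta)|+e^{-M}\right)~,\qquad z\in\mathbb C^k,\ |z|\le r~.
\end{equation}
\end{lemma}

\begin{proof}
Approximate $g$ within $e^{-M}/10$ by a Taylor polynomial $p$ of degree $CM$. For a polynomial $q$ in one variable, the weak-type inequality of Boole and Loomis gives $\mes\{t\in\R:|q'(t)|>T|q(t)|\}\le C\deg q/T$. Apply it to all the derivatives of $p$ on all the coordinate lines. Outside a set of measure $CM^{k+1}/T$ we get $|\partial^ap(\theta)|\le T^{|a|}|p(\theta)|$ for all $a$. Take $T=1/(10kr)$, sum the Taylor series, and apply the Schwarz lemma.
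\end{proof}

For real $\theta$ the eigenvalues $\lambda$ of $H_I$ are simple, with gaps at least $e^{-C|I|}$. Let $p_\lambda(x)$ be the diagonal entries of the spectral projections. We say that $\theta$ is \emph{$(N,r)$-generic} if the eigenvalues of all $H_I$, $I\subset[-N,N]$, extend holomorphically to the complex $r$-ball about $\theta$, and (\ref{eq:stable}) holds with $M=N^2$ for all the functions $\lambda-\lambda'$, $\partial_i\lambda$ and $p_\lambda(x)$. Here $\lambda$ and $\lambda'$ may come from different intervals. We have
\begin{equation}\label{eq:gen}
\mes\{\theta\text{ is not $(N,r)$-generic}\}\le N^Cr^{1/2}~.
\end{equation}
Indeed, $1/|\partial_EP_I(\lambda)|$ is the modulus of the product of the end values of a unit eigenvector. Hence the discriminant of $P_I$ has modulus at least $1$ at real points. It is at most $e^{CN^2}$ in the strip. By Lemma~\ref{l:boole}, the eigenvalues stay simple in the $r^{1/2}$-ball about $\theta$ outside a set of measure $N^Cr^{1/2}$. A second application of the lemma, inside these balls, proves (\ref{eq:gen}).

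Fix $A$ such that almost every $\theta$ is $(N,N^{-A})$-generic for all large $N$.

\paragraph{Germs} The next lemma is a form of the logarithmic bound on transport, cf.\ \cite{JL,SS}.

\begin{lemma}\label{l:local}
Let $\theta$ be real, let $\Lambda,\Lambda'$ be finite or infinite intervals, and let $\chi$ be supported in $\mathcal I$. Then $|\chi(H_\Lambda)(x,y)|\le C\|\chi\|_{C^6}e^{-|x-y|^c}$. If $\Lambda$ and $\Lambda'$ have the same intersection with $[x-N,x+N]$, then $|\chi(H_\Lambda)(x,x)-\chi(H_{\Lambda'})(x,x)|\le C\|\chi\|_{\rm Lip}e^{-N^c}$.
\end{lemma}

\begin{proof}
By (\ref{eq:ldt}) and Lemma~\ref{l:boole}, for each $E$ the interval $[1,\ell]$ is regular on some ball of phases of radius $\ell^{-C}$. Since $\alpha$ is Diophantine, every interval of length $\ell^{C'}$ contains a regular interval of length $\ell$. The resolvent identity gives $|G_\Lambda(x,y)|\le C|\Im E|^{-2}e^{-|x-y|^c}$. Both claims now follow, with the $C^6$ norm, from the Helffer--Sj\"ostrand formula. Mollification gives the Lipschitz norm in the second one.
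\end{proof}

Let $\mu_\theta$ be the spectral measure of $H_\theta$ at $\delta_0$, and let $d\mu=d\theta\,d\mu_\theta(E)$. By Lemma~\ref{l:local} and Borel--Cantelli, for $\mu$-a.e.\ $(\theta,E)$ and all large $N$ there is an eigenvalue $\lambda$ of $H_{[-N,N]}$ with $|\lambda(\theta)-E|\le e^{-N^c}$ and $p_\lambda(0)\ge N^{-4}$. Set
\[ f_N(z)=\lambda(\theta+z)~,\qquad|z|\le N^{-A}~.\]
By genericity, $|f_{N+1}-f_N|\le Ce^{-N^c}$ on the common domain. Hence the Taylor coefficients of $f_N$ converge to those of a formal series $f=\sum f_az^a$ with $f_0=E$. We call $f$ the \emph{germ} of $(\theta,E)$.

Let $J_Rf$ be the vector of derivatives of order at most $R$ at zero. In inequalities and integrals, $\nabla f$ and $\partial_uf$ also denote values at zero. Define the space of \emph{flat directions}
\[ V(f)=\{u\in\R^k:\ \partial_uJ_Rf=0\text{ for all }R\}~.\]
With $V=V(f)$, some $R=R(f)$ and a smaller $c$, the Cauchy estimates give
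\begin{gather}
|f_a-(f_N)_a|\le e^{-N^c}\quad(|a|\le N^c)~,\qquad|\partial_uf_N(z)|\le e^{-N^c}|u|\quad(u\in V,\ |z|\le N^{-A}/2)~,\label{eq:fN}\\
|\partial_uJ_Rf|\ge c(f)\dist(u,V)\qquad(u\in\R^k)~.\label{eq:nondeg}
\end{gather}

Moreover, $\nabla f\ne0$. Otherwise genericity would give $|f_N-E|\le Ce^{-N^c}$ on the whole ball. By (\ref{eq:ldt}), the ball contains a real phase at which all the subintervals of $[-N,N]$ of length $N^{c/2}$ are regular. At that phase $\dist(E,\spec H_{[-N,N]})\ge e^{-CN^{c/2}}$, a contradiction.

We denote by $g$ the germ of a variable point of $\mu$, and identify a finite-volume eigenvalue with its Taylor series.

\begin{lemma}\label{l:couple}
Outside a set of $\theta$ of measure $e^{-N^c}$ the following holds. Let $\Lambda,\Lambda'\ni0$ have the same intersection with $[-N,N]$, each being $\Z$ or a subinterval of $[-N^2,N^2]$. Then their spectral measures at $\delta_0$ can be coupled over $\mathcal I$ so that, apart from mass $e^{-N^c}$, the coefficients of order at most $N^c$ of the coupled germs differ by at most $e^{-N^c}$.
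\end{lemma}

\begin{proof}
Lemma~\ref{l:local} gives such a coupling of the energies, with some exponent $c'$. By (\ref{eq:gen}) we may assume that $\theta$ is $(m^2,\exp(-m^{c'/3}))$-generic for all $m\ge N$. Now use (\ref{eq:stable}) and the Cauchy estimates.
\end{proof}

Let $\varphi$ be a Lipschitz function of $J_Rg$, supported over $\mathcal I$. Then
\begin{equation}\label{eq:trace}
\int\varphi\,d\mu=\int\Big(\sum_{\lambda\in\spec H_{[1,m]}}\varphi(\lambda)-\sum_{\lambda\in\spec H_{[1,m-1]}}\varphi(\lambda)\Big)d\theta+O\big(\|\varphi\|_{\rm Lip}e^{-m^c}\big)~.
\end{equation}
To see this, insert $1=\sum_xp_\lambda(x)$. By Lemma~\ref{l:couple}, the sites in the left halves of the two intervals cancel, and so do those in the right halves after a shift. One middle site remains.

\begin{lemma}\label{l:reg}
$\N$ is absolutely continuous on $\mathcal I$, so that $d\mu=\N'(E)\,dE\,d\mu_E$ with probability measures $\mu_E$. For $d\N$-a.e.\ $E$ we have $\int\nabla g\,d\mu_E=0$. Further, fix $R$ and set
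\[\varphi_u(g)=|\partial_ug|+|\nabla g|\min(1,|\partial_uJ_Rg|)~.\]
Then, for small $w$, all $E$ outside a set of measure $w^c$, and all unit vectors $u$,
\begin{equation}\label{eq:reg}
\int_{|g_0-E|\le3w}\varphi_u\,d\mu\le Cw\Big(\N'(E)\int\varphi_u\,d\mu_E+w^c\Big)~.
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi$ be a Lipschitz function of $J_{R+1}g$ with $|\varphi|\le C|\nabla g|$. Let $\nu$ be the energy marginal of $\varphi\mu$, and $\nu_N$ its counterpart for $[-N,N]$. Take $N=\delta^{-\epsilon^2}$ with $\epsilon$ small, and tile $\T^k$ by cubes of side $\delta^{1/2}$.

Apart from measure $\delta^c$, each cube contains an $(N,\delta^\epsilon)$-generic point. On such a cube, $p_\lambda(0)$, $\varphi(\lambda)$ and $\nabla\lambda$ vary by at most $\delta^{2/5}$. The eigenvalues with $|\nabla\lambda|\le\delta^{1/8}$ contribute mass $O(\delta^{1/8})$. For each of the others, the image of the uniform distribution on the cube changes by $O(\delta^{1/8})$ in total variation under shifts of size at most $\delta$. Hence $\nu_N$ changes by $O(\delta^c)$ under such shifts.

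By Lemma~\ref{l:couple}, $\|\nu*\chi_\delta-\nu*\chi_{\delta/2}\|_1\le C\delta^c$ for a smooth mollifier $\chi_\delta$. Thus $\nu$ is absolutely continuous and $\|\nu-\nu*\chi_\delta\|_1\le C\delta^c$. Since $\nabla g\neq0$, the choice $\varphi=|\nabla g|$ proves the first claim. Chebyshev's inequality proves (\ref{eq:reg}) for $u$ in a $w^{c'}$-net, and then for all $u$, as $\varphi_u$ is Lipschitz in $u$. Finally, $\sum_\lambda\chi(\lambda)\nabla\lambda$ is a gradient on the torus, so $\int\chi(g_0)\nabla g\,d\mu=0$ by (\ref{eq:trace}).
\end{proof}

\paragraph{Typical points} From now on $(\theta_0,E_0)$ is a \emph{typical} point, that is, one outside a $\mu$-null set which we enlarge as we proceed. Its germ is $f$. We write $V=V(f)$, $d=\dim V<k$ and $L_0=L(E_0)$. Constants may depend on the point, and operators are taken at $\theta_0$ unless another phase is indicated.

By Shnol's theorem there is a polynomially bounded $\psi\ne0$ with $H_{\theta_0}\psi=E_0\psi$. We also have $0<\N'(E_0)<\infty$. The Thouless formula then gives $L(E_0+i\eta)\ge L_0$ for real $\eta$, and
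\begin{equation}\label{eq:lip}
L(E)\le L_0+C|E-E_0|\log(1/|E-E_0|)\qquad\text{for complex $E$ near $E_0$}~.
\end{equation}

\begin{lemma}\label{l:Z}
Let $|I|\le\ell$ and $\eta\ge e^{-\ell}$. The set of $\theta\in[0,1]^k$ at which some eigenvalue of $H_I$ satisfies $|J_{R+1}\lambda-J_{R+1}f|\le\eta$ lies within distance $\ell^C\eta$ of $\ell^C$ translates of $V$. Consequently, for small $\eta$,
\begin{equation}\label{eq:ball}
\mu\{|J_{R+1}g-J_{R+1}f|\le\eta\}\le\eta^{k-d}|\log\eta|^C~.
\end{equation}
\end{lemma}

\begin{proof}
Replacing $v$ by a trigonometric polynomial of degree $C\ell^3$ changes the jets by less than $\eta$. Take as variables the sines and cosines of the angles, the jet of $\lambda$, and one slack variable. Implicit differentiation of $P_I=0$ shows that our set is contained in the projection of a compact real algebraic set of degree $\ell^C$, in a fixed ball, on which the inequality holds with $2\eta$.

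Such a set has at most $\ell^C$ components, each of geodesic diameter at most $\ell^C$ \cite{DK}. Integrate $dJ_R\lambda$ along a path in a component. The displacement $\beta\in\R^k$ of the phase along the path satisfies $|\partial_\beta J_Rf|\le\ell^C\eta$, and (\ref{eq:nondeg}) gives the first claim. The second follows from it and Lemma~\ref{l:couple}, with $\ell$ a power of $|\log\eta|$.
\end{proof}

Define $\pi:\R\times\R^k\to\R^k$ by $\pi(x,p)=x\alpha-p$.

\begin{lemma}\label{l:dioph}
Let $W\subsetneq\R^{k+1}$ be spanned by integer vectors of length at most $X$, where $X\ge 2$. Then $|w|\le X^C|\pi w|$ for $w\in W$. In particular, if $C'$ is large, the integer vectors with $|w|\le X$ and $\dist(\pi w,V)\le X^{-C'}$ span a space of dimension at most $d$.
\end{lemma}

\begin{proof}
Take a non-zero integer vector $(q_0,q)\perp W$ of length at most $X^C$. For $w=(x,p)\in W$ we have $x(q_0+q\cdot\alpha)=q\cdot\pi w$, and $|q_0+q\cdot\alpha|\ge X^{-C}$. This proves the first claim. Apply it to the span of $d+1$ independent vectors to get the second.
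\end{proof}

\paragraph{Resonant sites} Let $n$ be large. Let $\ell$ be a fixed power of $\log n$ with $\ell^\sigma\ge\log^3n$, and set $\eta_0=e^{-\ell^\sigma}$. A site of $[-n,n]$ is \emph{resonant} if it lies in an interval of length $\ell$ which has an eigenvalue within $2\eta_0$ of $E_0$. Let $Q$ be at least $C\ell$ times the number of resonant sites. We record three properties.

\begin{enumerate}
\item[(R1)] By (\ref{eq:spec}), an interval of length $\ell$ which contains a non-resonant site is regular for $|E-E_0|\le\eta_0$. Hence solutions at these energies decay exponentially with the distance from the resonant sites and from the ends of their domain. Non-resonant Dirichlet ends can be ignored. An inhomogeneous term contributes at most $e^{C\ell}$ times its size.
\item[(R2)] Each $H_I$, $I\subset[-n,n]$, has at most $Q$ eigenvalues within $\eta_0$ of $E_0$: delete the resonant sites and use interlacing. Comparison with (\ref{eq:spec}) at $E_0+i\eta_0/n^2$ gives, for $|I|\ge\ell^C$ and $|E-E_0|\le\eta_0/n^2$,
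\[\log|P_I(\theta_0,E)|\ge|I|L_0-2|I|^{1-\sigma}+\sum_{|\lambda-E_0|\le\eta_0}\log|\lambda-E|~.\]
\item[(R3)] By genericity, an eigenvalue within $2\eta_0$ of $E_0$ has its jet within $n^C\eta_0$ of that of $f$. By Lemma~\ref{l:Z}, the resonant sites split into $\ell^C$ classes with the following property. If two sites in a class differ by $x$, then $|\pi(x,p)|\le C$ and $\dist(\pi(x,p),V)\le\eta_0^{1/2}$ for some $p\in\Z^k$.
\end{enumerate}

\section{Flat directions}\label{s:flat}

\paragraph{A sum rule} When the phase moves in a flat direction, $f$ stays constant. The poles produced by the eigenvalues which cross it must therefore cancel. This leads to the following identity.

\begin{prop}\label{p:sum}
For a typical point and every $u\in V$, \ $\int_{\{\partial_ug\ne0\}}(\nabla g-\nabla f)\,d\mu_{E_0}=0$.
\end{prop}

\begin{proof}
Let $|u|=1$. It suffices to treat the component along a unit vector $e$ with $\partial_ef\ne0$.

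\medskip\noindent\emph{Step 1: an isolated resonance.} Take $n_0$ large and define $n_1,\dots,n_k$ by $\log n_{j+1}=\log^4n_j$. Use the same $\ell$, chosen for $n_k$, at all these scales. Let $W_j$ be the span of the vectors $(x,p)$ as in (R3) with $|x|\le2n_j$. By Lemma~\ref{l:dioph}, $W_j=W_{j+1}$ for some $j<k$, and then the vectors defining $W_{j+1}$ have $|x|\le n_j^C$. At the scale $n=n_{j+1}$ we can therefore take
\[Q=\exp(\log^{1/3}n)~.\]

Call a site $x$ \emph{$D$-deep} if some $\xi$ supported in $[x-D,x+D]$ satisfies $\xi(x)=\max|\xi|=1$ and $\|(H-E_0)\xi\|\le e^{-D/Q^2}$. We only use $D\ge n^{1/3}$. By (R1), deep sites are resonant. A $D$-deep site is also $D'$-deep for $D'\le D/2$: cut $\xi$ at points at distance $cD'/Q$ from the resonant sites. Cutting $\psi$ in this way produces an $n/4$-deep site in $[-n/8,n/8]$.

Suppose that $x$ is $D$-deep, and put $D'=D/Q^{20}$. If there is a $D'$-deep site $x'$ with $3D'\le|x'-x|\le D/2$, replace $D$ by $D'$, and replace $x$ by whichever of $x,x'$ has fewer resonant sites within distance $D'$. This at least halves the number of resonant sites in $[x-D,x+D]$. So the process stops after at most $\log_2Q$ steps, with $D\ge n^{1/2}$.

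Relabel the sites so that the final $x$ is $0$, and let $\xi_*$ be its quasimode. In this proof, call $y$ \emph{free} if $D/Q^5\le|y|\le D/2$ and $y$ is at distance at least $D'$ from the resonant sites.

For free $y>0$, the operator $H_{(0,y]}$ has no eigenvalue within $e^{-QD'}$ of $E_0$. Indeed, let $\xi$ be such an eigenvector with maximum $1$. The maximum is attained in $(0,3D')$, since otherwise it would give a $D'$-deep site. So $|\xi(1)|\ge e^{-CD'}$, and this is the modulus of the Wronskian of $\xi$ and $\xi_*$ at the origin. The Wronskian is constant up to $Cne^{-QD'}$. By (R1), it is at most $e^{-cQD'}$ at a point at distance $QD'$ from the resonant sites, which is a contradiction. The same holds for $y<0$.

Set $h=Q^{-5}$ and $m=\lceil Q^{C_1}\rceil$, with $C_1$ large. Let $\mathcal F$ consist of the intervals $(0,y]$ and $[y,0)$ with $y$ free, and of all the intervals in $[-D,D]$ of length at least $m-1$ without resonant sites. By (R2),
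\begin{equation}\label{eq:F}
\log|P_I(\theta_0,E_0)|\ge|I|(L_0-h)~,\qquad I\in\mathcal F~.
\end{equation}
Let $I_*=[-D_-,D_+]$ have free ends, with $D_\pm\in[D/5,D/4]$. Because of $\xi_*$ and (\ref{eq:factors}), we have $\log|P_{I_*}(\theta_0,E_0)|\le|I_*|L_0-cD/Q^2$.

\medskip\noindent\emph{Step 2: moving along $u$.} Take $N=n^C$ so large that the errors in (\ref{eq:fN}) are below $e^{-n^2}$. Let $w$ be a sufficiently large negative power of $N$. For real $|\eta|\le w$, consider
\[\text{the phase }\ \theta_0+\eta e+tu\qquad\text{and the energy }\ E(\eta)=f_N(\eta e)~.\]
By genericity and (\ref{eq:fN}), the two bounds from Step 1 persist, up to $O(1)$, for complex $|t|\le w$. For $|t|\le8h$, (\ref{eq:up}) and (\ref{eq:lip}) give $\log|P_I|\le|I|(L_0+Ch)$. By the two-constants theorem,
\[\log|P_{I_*}|\le|I_*|L_0-D/Q^3~,\qquad|t|\le4h~.\]
By Jensen's formula and (\ref{eq:F}), each $P_I$ with $I\in\mathcal F$ has at most $Ch|I|$ zeros in $|t|\le4h$. At the points of $|t|\le2h$ at distance at least $e^{-Q}$ from these zeros,
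\begin{equation}\label{eq:cartan}
\big|\log|P_I|-|I|L_0\big|\le C|I|Q^{-4}~.
\end{equation}
Choose a grid $(t_j)$ in $[0,h]$ of step $\delta=e^{-Q/2}$ such that (\ref{eq:cartan}) holds, for all $I\in\mathcal F$, on all the circles with diameters $[t_j,t_{j+1}]$. A random offset will do, as there are only $n^C$ zeros.

Let $M_+^y=G_{(0,y]}(1,1)$ and $M_-^y=G_{[-y,0)}(-1,-1)$. We have the continued fraction identity
\begin{equation}\label{eq:cf}
M_+^{b}-M_+^{a}=\frac{P_{(a+1,b]}}{P_{(0,a]}\,P_{(0,b]}}~,\qquad a<b~.
\end{equation}
With $v_0$ the potential at $0$, we also have $v_0-E-M_+^{D_+}-M_-^{D_-}=P_{I_*}/(P_{(0,D_+]}P_{[-D_-,0)})$. On the circles this is $O(e^{-D/2Q^3})$.

Choose $b_1\in[D/Q^4,2D/Q^4]$ such that no resonant site has $\big||x|-b_1\big|\le3b_1/Q^2$, and let $b_2=b_1+\lfloor b_1/Q^2\rfloor$. Let $b$ be $b_1$ or $b_2$, and let $a=b-\lfloor b/Q^3\rfloor$. Apply (\ref{eq:cf}) along a chain of free points from $b$ to $D_\pm$, with consecutive ratios between $3/2$ and $3$. On the circles we obtain
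\begin{equation}\label{eq:mirror}
|M_+^b+M_-^b-(v_0-E)|\le\tau:=e^{-2bL_0+CbQ^{-4}}~,\qquad\text{whereas}\quad|M_\pm^b-M_\pm^a|\ge3\tau~.
\end{equation}

\medskip\noindent\emph{Step 3: the crossings cancel.} Fix one of the discs. Let $j_b,j_a,z_+$ be the numbers of zeros of $P_{(0,b]},P_{(0,a]},P_{(a+1,b]}$ in it. Define $z_-$ in the same way on the left. Let $\Gamma_\pm$ be the real symmetric Hankel matrix formed from the negative Fourier coefficients of $M^b_\pm$ on the circle. We use three classical theorems.
\begin{itemize}
\item By Kronecker's theorem, $\rank\Gamma_+=j_b$.
\item By the Hermite--Hurwitz theorem \cite[Ch.~XV]{Ga}, the signature of $\Gamma_\pm$ is the Cauchy index of $M^b_\pm$ over the diameter. Up to a common sign, this is the increment over the diameter of the number of eigenvalues below $E$.
\item By \cite{AAK}, the singular value $s_i(\Gamma_+)$, $i\ge0$, is the uniform distance on the circle from $M_+^b$ to the functions with at most $i$ poles in the disc.
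\end{itemize}
Suppose that $F$ has $i$ poles and $|F-M_+^b|\le2\tau$ on the circle. By Rouch\'e's theorem and (\ref{eq:cf}), $F-M_+^a$ has winding number $z_+-j_a-j_b$. Hence $i\ge j_b-z_+$. It follows that all but $z_\pm$ of the non-zero eigenvalues of $\Gamma_\pm$ exceed $\tau$ in modulus. Since $\|\Gamma_++\Gamma_-\|\le\tau$ by (\ref{eq:mirror}), the sum of the two signatures is at most $z_++z_-$ in modulus. The total of $z_++z_-$ over all the discs is at most $Chb/Q^3$.

Let $\nu_I(t)$ be the number of eigenvalues of $H_I$ below $E(\eta)$, and set
\[\nu=\nu_{(0,b_2]}-\nu_{(0,b_1]}+\nu_{[-b_2,0)}-\nu_{[-b_1,0)}~.\]
We have shown that
\begin{equation}\label{eq:TV}
\sum_j|\nu(t_{j+1})-\nu(t_j)|\le Ch(b_2-b_1)/Q~.
\end{equation}

At the grid points, $\nu$ is a sum of local terms. Indeed, $\nu_{(0,y]}-\nu_{(0,y)}$ is the indicator of $G_{(0,y]}(y,y)<0$. For $b_1<y\le b_2$, use the reflected form of (\ref{eq:cf}) to shorten the interval, first to length $b_1/Q^2$ and then dyadically to length $m$. This changes the Green function by at most $e^{-mL_0}$, while $|G_{(y-m,y]}(y,y)|\ge ce^{-CmQ^{-4}}$ by (\ref{eq:cartan}). So the increment equals $\nu_{(y-m,y]}-\nu_{(y-m,y)}$, and similarly for $y<0$.

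\medskip\noindent\emph{Step 4: averaging.} Regard each of these short operators as a function of its own phase, lifted to $[-1,2]^k$. Approximate its entries, and also $E(\eta)$, by polynomials of degree $m^C$, within $e^{-m^3}$ in $C^1$. This does not affect the counts at the grid points. All the sets below become semialgebraic of degree $m^C$.

A \emph{crossing} is a root $t\in[0,h]$ of $\lambda=E(\eta)$, where $\lambda$ is an eigenvalue of a short operator. Call it \emph{exceptional} if $\partial_u\lambda=0$ or $t>h-\delta$. Each of the other crossings moves with velocity $dt/d\eta=-\varkappa$, where $\varkappa=(\partial_e\lambda-E'(\eta))/\partial_u\lambda$.

The difference of two roots has at most $n^C$ monotone pieces as a function of $\eta$. Hence, outside a set of $\eta$ of measure $n^C\delta^{1/2}$, the values of $\varkappa$ within each grid interval differ by at most $\delta^{1/2}$. This set is smaller than any power of $n$ and can be ignored. Let $\phi_T$ denote truncation to $[-T,T]$. Then (\ref{eq:TV}) yields
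\[\Big|\sum_{\rm crossings}\pm\operatorname{sgn}(\partial_u\lambda)\,\phi_T(\varkappa)\Big|\le CT\big(h(b_2-b_1)/Q+\#\{\text{exceptional crossings}\}\big)~,\]
with the plus sign for intervals of length $m$ and the minus sign for length $m-1$.

Both sides are Birkhoff sums over $b_1<|y|\le b_2$. For a Diophantine shift, the discrepancy of a semialgebraic set of degree $m^C$ along $Y$ steps is at most $m^{C'}Y^{-c}$ \cite[Ch.~9]{Bbook}. Here this is $O(n^{-c})$, so we may replace the sums by integrals over the phase.

Now average over the energy $E(\eta)$ with a smooth weight of width $cw$ centred at $E_0$. By Sard's theorem, the exceptional crossings contribute $O(n^C\delta)$. For the others, change variables from the energy to $t$, divide by $h$, and apply (\ref{eq:trace}). We find that the average over this window, with respect to $\mu$, of the Lipschitz function
\[\partial_ug\cdot\phi_T\big((\partial_eg-\partial_ef)/\partial_ug\big)\]
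tends to zero as $n_0\to\infty$. By the Lebesgue differentiation theorem, applied to a countable dense family of functions of $\nabla g$, its $\mu_{E_0}$-integral vanishes. Let $T\to\infty$.
\end{proof}

\begin{cor}\label{c:V}
There is a function $E\mapsto V(E)$ such that $V(g)=V(g_0)$ $\mu$-almost everywhere.
\end{cor}

\begin{proof}
Fix $q\in\mathbb Q^k$, and let $u=u(f)$ be its orthogonal projection on $V(f)$. Sample $E$ from $d\N$, and then $f$ and $g$ independently from $\mu_E$. We first claim that, almost surely, $\partial_ug=0$ implies $u\in V(g)$.

Restrict $f$ to a set on which the constants in (\ref{eq:fN}) and (\ref{eq:nondeg}) are uniform. Then $V(f)$ is determined, within $e^{-N^c}$, by the cube of side $N^{-2A}$ containing the phase and by the index of the eigenvalue $f_N$. So $u(f)$ is within $e^{-N^c}$ of one of $N^C$ fixed vectors $u'$. Apply Lemma~\ref{l:boole} to the functions $\partial_{u'}\lambda$. For each $R'$, with probability tending to one, $|\partial_{u'}J_{R'}g_N|\le N^{C}(|\partial_{u'}g_N|+e^{-N})$ for all these $u'$. The claim follows as $N\to\infty$.

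Now suppose that $\mu_E\{\partial_ug\ne0\}>0$. By Proposition~\ref{p:sum}, the mean of $\nabla g$ over this set is $\nabla f$. Almost every $g$ outside this set has $u\in V(g)$, so the proposition applies to $g$ too and gives $\nabla g=\nabla f$. Thus $\int\nabla g\,d\mu_E=\nabla f\ne0$, contrary to Lemma~\ref{l:reg}. Hence $u(f)\in V(g)$ almost surely. So $V(f)\subset V(g)$, and equality follows by symmetry.
\end{proof}

\paragraph{Transport along flat directions} Since all the germs at energy $E$ are constant along $V(E)$, eigenvalues rarely cross $E$ when the phase moves in these directions.

\begin{lemma}\label{l:hit}
There are $c_1>0$ and sets $\mathcal S_w\subset\mathcal I$, for small dyadic $w$, with the following properties.
\begin{enumerate}
\item If $E\in\mathcal S_w$, $t\in V$ and $|t|\le w^{-c_1}$, then outside a set of $\theta$ of measure $w^{c_1}$ we have $\mu_{\theta+st}([E-w,E+w])\le w^{c_1}$ for all $s\in[0,1]$.
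\item $E_0\in\mathcal S_w$, and $\mes([E_0-r,E_0+r]\setminus\mathcal S_w)=o(r)$ when $w^{o(1)}\le r\le|\log w|^{-C}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N=w^{-\epsilon}$ with $\epsilon$ small, and let $\mathcal B$ be the set of phases which are not $(N,w^{1/2})$-generic. Outside a set $\mathcal E_w$ of energies of measure $w^c$ we have (\ref{eq:reg}) and, by Chebyshev's inequality,
\[\N'(E)\le w^{-1/4}~,\qquad\mu\{|g_0-E|\le3w\}\le w^{3/4}~,\qquad\mu\{|g_0-E|\le3w,\ \theta\in\mathcal B\}\le w^{11/10}~.\]
Let $\mathcal S_w$ consist of the $E\notin\mathcal E_w$ such that $\dist(u,V(E))\le w$ for all unit $u\in V$.

For such $E$ and $u$, set $q(\theta)=\|\chi((H_{[-N,N]}-E)/w)\delta_0\|^2$, where $\chi$ is a smooth cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We always have $|\partial_uq|\le C\sqrt q/w$. Outside $\mathcal B$ we have
\[|\partial_uq|\le C\sum_{|\lambda-E|\le2w}p_\lambda(0)\left(|\partial_u\lambda|/w+w^{-1/2}\right)+e^{-N}~.\]
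By Lemma~\ref{l:couple} and the choice of $E$, $\int(q+|\partial_uq^{3/2}|)\,d\theta\le w^c$. Integration along the segment and Chebyshev's inequality give the first item.

By Borel--Cantelli, $E_0\in\mathcal S_w$ for small $w$. Also, $E_0$ is a density point of $\{E:\dim V(E)=d\}$. Take $E$ in this set with $|E-E_0|\le r$ and $E\notin\mathcal E_w\cup\mathcal E_{w'}$, where $w'$ is a large power of $w$. For a unit vector $u\in V(E)$, the left-hand side of (\ref{eq:reg}) at scale $w'$ is at most $Cw'^{1+c}$.

On the other hand, let $N'=|\log w|^{C'}$ with $C'$ large. The eigenvalue $f_{N'}$ has weight at least $N'^{-4}/2$ near $\theta_0$, and it passes through the level $E$ there. By (\ref{eq:nondeg}) and Lemma~\ref{l:couple}, it contributes at least $N'^{-C}w'\dist(u,V)-w'^2$. Hence $\dist(u,V)\le w'^{c/2}$. The dimensions of $V(E)$ and $V$ agree, so $E\in\mathcal S_w$.
\end{proof}

The next lemma converts quasimodes into $\mu$-mass. In it, $B'$ is any sufficiently large constant.

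\begin{lemma}\label{l:tube}
Let $n$ be large, $n^{-2B'}\le r\le n^{-B'}$ and $e^{-n}\le\delta\le e^{-\log^2n}$. Let $b$ be real-analytic, with $|b-f_n|\le e^{-\log^2n}$ in the complex ball $|z|\le n^{-A}$. Suppose that, for real $|z|\le2r$, the operator $H_{\theta_0+z}$ has a $p$-dimensional space of $\delta$-quasimodes at $b(z)$ supported in $[-n,n]$.

Let $\mathcal T=\{\theta_0+\beta+t\}$, where $\beta\in V^\perp$, $|\beta|\le r$, and $t$ runs over a unit ball of $V$ contained in $|t|\le n$. Put $\tilde b(\theta_0+\beta+t)=b(\beta)$, and let $\tilde b_a(\theta)$ be its Taylor coefficients at $\theta$. Then
\[\sum_{|x|\le n^{C_0}}\int_{\mathcal T}\mu_{\theta+x\alpha}\left\{g:\ |g_a-\tilde b_a(\theta)|\le\delta n^{C(|a|+1)}\text{ for }|a|\le n\right\}d\theta\ \ge\ c\,p\,r^{k-d}~.\]
The constants $c$ and $C_0$ do not depend on $B'$ or $p$.
\end{lemma}

\begin{proof}
We first show that, for each $t$ and at least half of the $\beta$,
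\begin{equation}\label{eq:mass}
\sum_{|x|\le n^{C_0}}\mu_{\theta_0+\beta+t+x\alpha}\big([b(\beta)-C\delta,b(\beta)+C\delta]\big)\ge p/2~.
\end{equation}

Let $C_2$ be large. Apply Lemma~\ref{l:hit} at $E_0$ with $w_1\asymp n^{-C_3}$, where $C_3\gg C_2$. It gives a phase $\theta_*$ such that $\mu_{\theta_*+st+x\alpha}([E_0-w_1,E_0+w_1])\le w_1^{c_1}$ for all $s\in[0,1]$ and $|x|\le n^{C_2}$. Choose $y_\pm$ with $2n^{C_2}<\pm y_\pm\le n^{C_0}$ such that $\theta_0+y_\pm\alpha$ are within $w_1^2$ of $\theta_*$ on the torus. Let $\Lambda=[y_-,y_+]$. For $|\theta-\theta_0|\le2r\le w_1^2$ and all $s$, the sites within $n^{C_2}$ of the ends of $\Lambda$ give weight $O(w_1^{c_1})$ to $[E_0-w_1/2,E_0+w_1/2]$ at the phase $\theta+st$.

Next apply Lemma~\ref{l:hit} with $w$ so small a power of $\delta$ that $w^{c_1}\le\delta^{k+3}$. Recall that $|\nabla b|\ge c$. By Fubini's theorem, for most $\beta$ there are a phase $\theta$ within $\delta$ of $\theta_0+\beta$ and levels $E_\pm\in b(\beta)\pm[C'\delta,2C'\delta]$ such that
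\[\mu_{\theta+st+x\alpha}([E_\pm-w,E_\pm+w])\le w^{c_1}\qquad\text{for all }x\in\Lambda,\ s\in[0,1]~.\]

Let $0\le\chi\le1$ be a smooth cutoff equal to $1$ on $[E_-,E_+]$ and supported within $w$ of it. Set $X(s)=\mathbf 1_\Lambda\chi(H_{\theta+st})\mathbf 1_\Lambda$. Then
\[\operatorname{tr}(X-X^2)=\sum_{x\in\Lambda}(\chi-\chi^2)(H)(x,x)+\sum_{x\in\Lambda,\,y\notin\Lambda}|\chi(H)(x,y)|^2=o(1)~.\]
Here the first sum is small by the choice of $E_\pm$. The second is small by the choice of $\Lambda$ for $x$ near the ends, and by Lemma~\ref{l:local} for the other $x$. By continuity, the number of eigenvalues of $X(s)$ near $1$ does not depend on $s$. At $s=0$ it is at least $p$, if $C'$ is large. Taking $s=1$ and moving the phase back by at most $\delta$, we obtain (\ref{eq:mass}).

Now use Lemma~\ref{l:couple} to pass to eigenvalues $\lambda$ of intervals of length $n^C$. Apply (\ref{eq:gen}) and Lemma~\ref{l:boole} to the functions $\lambda-\tilde b$. Outside a part of $\mathcal T$ of relative measure $n^{-C_0-1}$, the bound $|\lambda-\tilde b|\le C\delta$ at a point extends, with a larger constant, to a complex ball of radius $n^{-C}$. The Cauchy estimates finish the proof.
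\end{proof}

\begin{prop}\label{p:rat}
$V=\pi W$ for a rational subspace $W\subset\R^{k+1}$ of dimension $d$. Consequently, the number of resonant sites in $[-n,n]$ is at most a power of $\log n$, and the sets $\mathcal T+x\alpha$, $|x|\le n^{C_0}$, of Lemma~\ref{l:tube} cover the points of the torus with bounded multiplicity.
\end{prop}

\begin{proof}
For the first claim we may assume $d\ge1$. Lemma~\ref{l:tube} applies with $b=f_n$, $p=1$ and $\delta=e^{-n^c}$. Indeed, by Lemma~\ref{l:local}, a smooth spectral cutoff of $\delta_0$ near $f_n$ is a suitable quasimode.

So each of $cn^d$ separated unit balls of $V$ contains a point $t$ such that, for some $|\beta|\le r$ and $|x|\le n^{C_0}$, the phase $\theta_0+\beta+t+x\alpha$ belongs modulo $\Z^k$ to the set of Lemma~\ref{l:Z}. Here $\eta=Cr$, and $\ell$ is a power of $\log n$ by Lemma~\ref{l:couple}. At least $n^d/\log^Cn$ of these phases lie near the same translate of $V$.

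Their differences give integer vectors $w$ with $|w|\le Cn^{C_0}$, $\dist(\pi w,V)\le r^{1/2}$ and $\pi w=t'-t+O(1)$. These vectors span a space $W_n$ of dimension at least $d$, since otherwise there would be only $O(n^{d-1})$ points $t$. For large $B'$, Lemma~\ref{l:dioph} gives $\dim(W_n+W_{n+1})\le d$. Hence $W_n=W$ is eventually constant, and $\pi W=V$.

By Lemma~\ref{l:dioph} again, for large $X$ every integer vector with $|w|\le X$ and $\dist(\pi w,V)\le X^{-C'}$ belongs to $W$. Only finitely many integer vectors of $W$ have $|\pi w|\le C$. This bounds the multiplicity and, by (R3), the number of resonant sites.
\end{proof}

\section{Resonant eigenvalues are translates of each other}\label{s:rigid}

Fix a small $\epsilon>0$. For small $r$, let $f_a(\beta)$ be the Taylor coefficients at $\beta$ of $f_N$, where $N=\lceil r^{-\epsilon}\rceil$. Define
\[U(r,\ell)=\left\{g:\ \exists\beta\in V^\perp,\ |\beta|\le r,\ \text{ such that }\ |g_a-f_a(\beta)|\le e^{-\ell}\text{ for }|a|\le\ell\right\}~.\]
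Let $r_j=\exp(-(1+\epsilon)^j)$ and $\ell_j=r_j^{-\epsilon'}$, where $\epsilon'\ll\epsilon$.

\begin{lemma}\label{l:vol}
If $B_1$ is large and $U_j=U(r_j,|\log r_j|^{B_1})$, then
\[\mu(U_j)=O(r_j^{k-d})~,\qquad\mu\big(U_j\setminus U(r_j,\ell_j)\big)=o(r_j^{k-d})~.\]
\end{lemma}

\begin{proof}
Let $K_j(\ell)=\mu(U(r_j,\ell))/r_j^{k-d}$; it is non-increasing in $\ell$. We claim that, for large $j$,
\begin{equation}\label{eq:mono}
K_{j+1}(5\ell)\le(1+r_j^{c})K_j(\ell)+r_j^{c}~,\qquad\log^2r_j\le\ell\le\ell_j~.
\end{equation}
Write $r=r_j$ and $r'=r_{j+1}$. The set $\mathcal B$ of phases which are not $(N,r^{1/4})$-generic has measure at most $r^{1/10}$. For the balls $D(f,\eta)$ appearing in (\ref{eq:ball}), Fubini's theorem gives
\[\int\frac{\mu(\mathcal B\cap D(f,\eta))}{\mu(D(f,2\eta))}\,d\mu(f)\le\mu(\mathcal B)~.\]
Take $\eta=r|\log r|$. By Borel--Cantelli and (\ref{eq:ball}), at a typical point the part of $U(r',5\ell)$ over $\mathcal B$ has mass at most $r^{k-d+1/20}$. This accounts for the last term in (\ref{eq:mono}).

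By Lemma~\ref{l:couple}, we may replace the rest of $U(r',5\ell)$ by a set of pairs $(\theta,\lambda)$, where $\theta\notin\mathcal B$ and $\lambda\in\spec H_{[-N,N]}$ has weight $p_\lambda(0)$. Move $\theta$ by $\beta'\in V^\perp$ with $|\beta'|\le r-2r'$. The weight changes by a factor $1+O(r^{3/4})$.

The function $\lambda(\theta+z)-f_N(\beta+z)$ is bounded for $|z|\le r^{1/4}$, and its coefficients of order at most $5\ell$ are $O(e^{-5\ell})$. Its coefficients at $\beta'$ of order at most $\ell$ are therefore below $e^{-2\ell}$. So the moved pair corresponds to an element of $U(r,\ell)$, with parameter $\beta+\beta'$. By (\ref{eq:nondeg}), the moved pair determines $\beta+\beta'$ within $Ce^{-\ell}$. Thus it can arise only for $\beta'$ in a ball of radius $r'+Ce^{-\ell}$. Integration over $\beta'$ gives (\ref{eq:mono}).

Since $\ell_{j+1}\ge5\ell_j$, the sequence $K_j(\ell_j)$ has a finite limit $K_\infty$. Since $5^j$ is a power of $|\log r_j|$, we can also iterate (\ref{eq:mono}) from $K_j(|\log r_j|^{B_1})$ down to $K_i(\ell_i)$, for any fixed large $i$. This gives $\limsup_jK_j(|\log r_j|^{B_1})\le K_\infty$.
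\end{proof}

\begin{prop}\label{p:rigid}
There are $B$ and $K$ such that the following holds for large $n$. Let $I\subset[-n,n]$ and $e^{-n}\le\delta\le e^{-\log^Bn}$. Consider the eigenvalues $\lambda_b$ of $H_I$ which are within $e^{-\log^Bn}$ of $E_0$ and whose unit eigenvectors are at most $\delta$ at the ends of $I$.
\begin{enumerate}
\item There are at most $K$ of them.
\item There are $r\ge n^{-C}$, a bounded holomorphic function $F$ on $|z|\le10r$, and vectors $\beta_b\in V^\perp$ with $|\beta_b|\le2r$, such that
\begin{gather*}
|\lambda_b(\theta_0+z)-F(z+\beta_b)|\le\delta^c\qquad(z\in V^\perp\otimes\mathbb C,\ |z|\le r)~,\\
|\beta_b-\beta_{b'}|\le n^C\big(|\lambda_b(\theta_0)-\lambda_{b'}(\theta_0)|+\delta^c\big)~.
\end{gather*}
\end{enumerate}
\end{prop}

\begin{proof}
Take $B\ge B_1+2$ and $r=r_j\in[n^{-2B'},n^{-B'}]$, with $B'$ so large that $\ell_j\ge n$. By genericity, the assumptions persist on $|z|\le n^{-A}$ up to a constant factor, with $f_n(z)$ in place of $E_0$.

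If there are $p$ eigenvalues, apply Lemma~\ref{l:tube} to the function $f_n$. Together with Proposition~\ref{p:rat}, it gives $\mu(U_j)\ge cpr^{k-d}$. By Lemma~\ref{l:vol}, $p$ is bounded.

Next apply Lemma~\ref{l:tube} to the function $\lambda_b(\theta_0+\cdot)$, with $p=1$. The germs which it provides belong to $U_j$ and have mass at least $cr^{k-d}$. By Lemma~\ref{l:vol}, one of them belongs to $U(r_j,\ell_j)$. So there are $\beta',\beta''\in V^\perp$, of length at most $r$, such that
\[|\lambda_b(\theta_0+\beta'+z)-f_N(\beta''+z)|\le\delta n^C~,\qquad z\in V^\perp\otimes\mathbb C,\ |z|\le n^{-C}~.\]
Both functions are bounded for $|z|\le r^{1/2}$. The three-circles theorem gives the first bound, with $F=f_N$ and $\beta_b=\beta''-\beta'$. The second follows from genericity and (\ref{eq:nondeg}).
\end{proof}

\section{Proof of the main theorem}\label{s:proof}

It suffices to prove (\ref{eq:decay}) for the polynomially bounded solution $\psi$ at a typical point. Then, for almost every $\theta$, the spectral measures of the cyclic pair $\delta_0,\delta_1$ are carried on $\mathcal I$ by eigenvalues with the stated decay.

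Suppose that (\ref{eq:decay}) fails. Then $|\psi(x_n)|\ge\exp(-n^{1-c})$ along a sequence with $|x_n|=n\to\infty$. We call a quantity \emph{negligible} if it is at most $\exp(-n^{1-o(1)})$. We write $X\lesssim Y$ if $X\le Y\exp(n^{1-c})$ for some $c>0$. After passing to a subsequence, each of boundedly many non-negative quantities is either negligible or $\gtrsim1$. We pass to such subsequences without further mention.

\paragraph{The resonant sites} We work in $[-n^2,n^2]$. By Proposition~\ref{p:rat}, the number of resonant sites there is at most a power of $\log n$. Call an interval \emph{admissible} if its ends are at distance at least $\log^{B_*}n$ from them, where $B_*$ is large.

By (R1) and Proposition~\ref{p:rigid}, the largest admissible interval has at most $K$ eigenvalues within $e^{-\log^Bn}$ of $E_0$; here we may take $B$ as large as we like. By (R1), the eigenvalues of the other admissible intervals in this range are within $\exp(-c\log^{B_*}n)$ of its spectrum. By the pigeonhole principle there is $B_2$, with $B+1\le B_2\le B+4K+4$, such that no admissible interval has an eigenvalue whose distance from $E_0$ lies between $\exp(-\log^{B_2+2}n)$ and $\exp(-\log^{B_2-1}n)$. Call the eigenvalues nearer than this range \emph{close}, and set $r_0=\exp(-\log^{B_2}n)$.

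A \emph{centre} is a site where an eigenvector of an admissible interval, with a close eigenvalue, attains its maximum. By (R1), each centre carries a quasimode with support of power-logarithmic length. So all the centres lie within power-logarithmic distance of at most $K$ points.

By (R2), long admissible intervals without centres are regular. Hence $\psi$ and the eigenvectors with close eigenvalues decay exponentially away from the centres. In particular, there is a centre within power-logarithmic distance of the origin.

Along a subsequence, the logarithms of the distances between our $K$ points, divided by $\log n$, converge. We can thus choose $N=n^{1+o(1)}$ such that $x_n$ and all the centres in $[-3N,3N]$ lie in $|x|\le N/\log^5n$. These centres can be organised in two ways.
\begin{itemize}
\item They form boundedly many \emph{cores} of diameter $n^{o(1)}$, at mutual distances at least $n^c$.
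\item They lie in the middle thirds of boundedly many intervals $\mathcal G_i$, called \emph{groups}. The groups have length $n^{1-c}$ and mutual distances $n^{1+o(1)}$. We number them from left to right.
\end{itemize}

Let $\Lambda$ be an admissible interval with ends near $\pm N$. Let $\lambda_1,\dots,\lambda_K$ be its close eigenvalues; we reuse the letter $K$. Their eigenvectors are $O(e^{-cN})$ at the ends, so Proposition~\ref{p:rigid} applies with $\delta=e^{-cN}$. They are concentrated in an interval of length $CN/\log^5n$. By the Wronskian bound \cite[Lemma 4.1]{FSW} (see also \cite{HSY}),
\begin{equation}\label{eq:sep}
|\lambda_b-\lambda_{b'}|\ge\exp(-CN/\log^5n)~,\qquad b\ne b'~.
\end{equation}
Therefore the normalised restriction of $\psi$ to $\Lambda$ is within $e^{-cN}$ of one eigenvector, say $\xi_1$. We shall prove that
\begin{equation}\label{eq:goal}
\xi_1\text{ is negligible on all the groups but one.}
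\end{equation}
That group must contain the origin. The site $x_n$ is either at distance $n^{1-o(1)}$ from all the centres, or within $n^{1-c}$ of another group. In both cases $\psi(x_n)$ is negligible, which is the desired contradiction.

\paragraph{Continuation in the phase} Fix a small $\epsilon>0$ and put $M=n^\epsilon$. The letter $a$ will denote constants in $(0,\epsilon]$ which may depend on $\epsilon$ and may decrease from line to line. The constants in $\lesssim$ do not depend on $\epsilon$. The phase is now $\theta_0+z$, with $z\in V^\perp\otimes\mathbb C$.

We may assume that $\theta_0+x\alpha$ is $(3M,M^{-A})$-generic for every resonant $x$, increasing $A$ if necessary. To justify this, restrict to a set of typical points with uniform constants, and take $n$ dyadic and $\epsilon$ rational. Given $\theta'$, count the $x$ such that $x$ is resonant for one of these points with phase $\theta'-x\alpha$. The energy of that point is within $2\eta_0$ of one of $\ell^2$ eigenvalues at $\theta'$. The origin is always resonant. So, if $x$ and $x'$ correspond to the same eigenvalue, then $x-x'$ is resonant for the first point, with $6\eta_0$ in place of $2\eta_0$. This factor does not affect Proposition~\ref{p:rat}, and the count is at most $\log^Cn$. By Fubini's theorem and (\ref{eq:gen}), the assumption fails on a set of phases of measure at most $n^{-a}$. Borel--Cantelli applies.

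Surround each core by an admissible interval $B_i$ extending about $M$ to each side. Each $B_i$ has a close eigenvalue, and there are $K$ of these in total. Let $F_0(z)$ be the continuation of one of them. The others are within $C\exp(-\log^{B_2+2}n)$ of $F_0$ for $|z|\le n^{-C}$, by the genericity of $\theta_0$. By the three-circles theorem, they are within $o(r_0)$ of $F_0$ for $|z|\le M^{-A}/2$. Now (\ref{eq:stable}) and (R2) show that
\begin{equation}\label{eq:ring}
\text{all the $B_i$ are regular for }|z|\le M^{-A-2},\quad r_0\le|E-F_0(z)|\le2r_0~.
\end{equation}

Cover the part of $\Lambda$ outside the middle halves of the $B_i$ by a family $\mathcal W$ of $O(\log n)$ admissible intervals without centres, of length at least $M/10$. Do this so that each site lies in some $I\in\mathcal W$ at distance at least $|I|/10$ from $\Lambda\setminus I$. In each gap between consecutive groups, choose an admissible interval $I'$ which is approximately its middle third. Add to $\mathcal W$ admissible initial and final segments of $I'$ of lengths about $M,2M,4M,\dots$. Define
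\[\Phi(z,E)=\sum_{I\in\mathcal W}\Big(\frac{\log|P_I|}{|I|}-L_0\Big)+\Big(\frac{\log\max_{j\le K}|\partial_E^jP_\Lambda|}{|\Lambda|}-L_0\Big)~.\]
By (\ref{eq:up}) and (\ref{eq:lip}), each term is at most $n^{-a}$ for $|z|\le M^{-A-2}$ and $|E-F_0(z)|\le2r_0$. By (R2), each term is at least $-n^{-a}$ at $(0,\lambda_b)$. By genericity, this remains true along $\lambda_b(\theta_0+z)$ for $|z|\le n^{-C}$.

Let $c_0=L_0/1000$. Assign to an eigenvalue $E$ of $H_\Lambda(\theta_0+z)$ the score $\max(\Phi,-c_0)$ if $|E-F_0(z)|\le2r_0$, and the score $-c_0$ otherwise. If the score exceeds $-c_0$, all the intervals of $\mathcal W$ are regular. By (\ref{eq:ring}), such an eigenvalue has $|E-F_0(z)|<r_0$, since otherwise $\Lambda$ would be covered by regular intervals. Hence the sum $\Psi_j(z)$ of the $j$ largest scores is continuous and plurisubharmonic.

For real $z$, the eigenvectors with score above $-c_0$ are within $o(1)$ of the span of the $K$ local eigenvectors of the $B_i$. So $\Psi_{K+1}\le-c_0+n^{-a}$ at real points. By the two-constants theorem, this bound extends to complex $z$ after we shrink the ball by a factor $n^{-a}$. Where $\Psi_K>-c_0/4$, exactly $K$ eigenvalues therefore have score above $-c_0/3$, and the others have score below $-c_0/2$. We call these $K$ eigenvalues \emph{principal}. Their symmetric functions are holomorphic.

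Call a set \emph{thick} if it contains $\{|z|<\rho:\Psi(z)>-1\}$, where $\rho\ge n^{-C\epsilon}$ and $\Psi$ is a continuous plurisubharmonic function on the ball $|z|<\rho$ with
\begin{equation}\label{eq:thick}
\Psi\le n^{-a}~,\qquad\Psi(0)\ge-n^{-a}~.
\end{equation}
Such functions can be added, or multiplied by $n^{a/2}$. So the intersection of two thick sets is thick, and so is $\{\Psi>-n^{-a/2}\}$. On a thick set, the principal eigenvalues are defined and have $\Phi\ge-n^{-a}$.

\begin{lemma}\label{l:prop}
Let $u_1\ge\dots\ge u_m$ be boundedly many functions on a thick set, whose partial sums $U_j=u_1+\dots+u_j$ are plurisubharmonic and continuous with values in $[-\infty,\infty)$. Suppose that $u_1\le CN$, and that $u_1\le n^{1-a}$ at real points. Let $n^{1-o(1)}\le s\le N$. Suppose that $u_j(0)\ge-n^{1-a}$ for $j\le q$, and that $u_j\le-s$ on $|z|\le n^{-C}$ for $j>q$.

Then, on a thick set, $|u_j|\le n^{1-a}$ for $j\le q$ and $u_j\le-s/\log^2n$ for $j>q$.
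\end{lemma}

\begin{proof}
For large $C'$, the function $\tilde U_j=\max(U_j+C'N\Psi,-N)$, extended by $-N$, is plurisubharmonic on the whole ball. It is $O(N)$, and at most $n^{1-a}$ at real points. So it is at most $n^{1-a}$ on a ball smaller by a factor $n^{-a}$. A suitable multiple of $\tilde U_q$ satisfies (\ref{eq:thick}); together with the bound on $\tilde U_1$, this proves the first claim. Next, $\tilde U_{q+1}\le-s/2$ for $|z|\le n^{-C}$. By the three-circles theorem, $\tilde U_{q+1}\le-cs/\log n$ on half of the ball. This proves the second claim.
\end{proof}

\paragraph{The splittings persist} Apply Lemma~\ref{l:prop} to the logarithms of the pairwise distances between the principal eigenvalues. On a thick set, these eigenvalues split into \emph{clusters} of negligible diameter, at mutual distances at least $e^{-X}$, where $X=n^{1-a}$.

Let $\mathcal C$ be a cluster at a point of this set. By the Cauchy estimates, $\Phi>-c_0/3$ within $\varrho=e^{-CX}$ of $\mathcal C$. So there are no other eigenvalues within $\varrho$ of $\mathcal C$. The last term of $\Phi$ and Harnack's inequality then give
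\begin{equation}\label{eq:resolv}
|P_\Lambda(E)|\ge e^{|\Lambda|L_0-C'X}\prod_{\lambda\in\mathcal C}|E-\lambda|~,\qquad\dist(E,\mathcal C)\le\varrho/2~.
\end{equation}
By Cramer's rule, $\|G_\Lambda\|\le e^{C''X}$ on a circle of radius $\varrho/4$ around $\mathcal C$. Hence the mean $T$ of the cluster is holomorphic and bounded in a ball of radius $ce^{-C''X}$ around the point. At real points $|\nabla T|\le C$.

Consider a cluster $\mathcal C$ at $z=0$. By Proposition~\ref{p:rigid}, the differences of its vectors $\beta_b$ are at most $e^{-s}$ for some $s=n^{1-o(1)}$. For $b\in\mathcal C$, let $\mathcal D_b$ be the differential operator whose symbol is the Taylor polynomial, of degree $\lceil N/s\rceil=n^{o(1)}$, of
\[\zeta\longmapsto|\mathcal C|\Big/\sum_{b'\in\mathcal C}e^{(\beta_{b'}-\beta_b)\cdot\zeta}~.\]
This function is holomorphic and bounded for $|\zeta|\le ce^{s}$. Proposition~\ref{p:rigid} therefore gives $|\lambda_b-\mathcal D_bT|\le e^{-cN}$ for $|z|\le n^{-C}$.

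For each numbering of the principal eigenvalues at $z$, define a residual. It is $\max_b|\lambda_b-\mathcal D_bT|$ if the numbering induces the same partition into clusters as at $z=0$, and $1$ otherwise. Apply Lemma~\ref{l:prop} to the logarithm of the product of the $K!$ residuals. At each point of a thick set, some numbering has residual at most $\exp(-N/\log^3n)$. By (\ref{eq:sep}), this is far below all the initial distances.

Within a cluster, $|\mathcal D_bT-\mathcal D_{b'}T|\le|\beta_b-\beta_{b'}|(|\nabla T|+1)$. So, in that numbering, each distance within a cluster is at most $e^{CX}$ times its initial value. At real points it is at most $n^C$ times its initial value. Finally, apply Lemma~\ref{l:prop} to the logarithm of the product of these ratios. On a thick set, each ratio is at least $\exp(-n^{1-a})$.

Sort the negligible initial distances into \emph{levels} $\varsigma_1>\dots>\varsigma_m$. This means that $\varsigma_{l+1}/\varsigma_l$ is negligible, and that a distance $\Delta$ of level $l$ satisfies $\varsigma_l\lesssim\Delta\le\varsigma_l$. By what we have proved, each distance within a cluster has a well-defined level throughout a thick set.

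For a principal eigenvalue $\lambda$ and $1\le l\le m+1$, let $\Pi_l(\lambda)$ be the spectral projection corresponding to $\lambda$ and to the eigenvalues whose distance from $\lambda$ has level at least $l$. Thus $\Pi_1$ corresponds to the whole cluster, and $\Pi_{m+1}$ to $\lambda$ alone. These projections are locally holomorphic, and by (\ref{eq:resolv}) their norms are at most $e^{CN}$. Moreover, for $l\le m$,
\begin{equation}\label{eq:diam}
\text{at real points, the eigenvalues belonging to $\Pi_l(\lambda)$ are within $n^C\varsigma_l$ of $\lambda$.}
\end{equation}

\paragraph{The induction} Let $\A_l$ be the set of $i$ such that, at $z=0$, the weight $\sum_{x\in\mathcal G_i}\Pi_l(\lambda_1)(x,x)$ is not negligible. Then $\A_1\supset\A_2\supset\cdots$. We prove by induction that
\begin{equation}\label{eq:rank}
|\A_l|=\rank\Pi_l(\lambda_1)~,\qquad1\le l\le m+1~.
\end{equation}
For $l=m+1$ this is (\ref{eq:goal}).

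We begin with an observation which holds for any principal $\lambda$ at a real point of the thick set. Let $x_i$ maximise $\Pi_1(x,x)$ over $\mathcal G_i$. The Wronskian of two unit vectors in $\Ran\Pi_1$ is negligible. Compare a unit vector $\xi\in\Ran\Pi_1$ which vanishes at $x_i$ with the normalised vector $\Pi_1\delta_{x_i}$. We see that $\xi$ is negligible at a neighbour of $x_i$, and hence on all of $\mathcal G_i$. Consequently, for every unit $\xi\in\Ran\Pi_1$,
\[\|\mathbf 1_{\mathcal G_i}\xi\|\le N|\xi(x_i)|+\text{a negligible term}~.\]
The weight of $\xi$ outside the groups is $o(1)$. So, if $\Pi_l$ has negligible weight on the groups with $i\notin\A_l$, then
\begin{equation}\label{eq:eval}
\|\xi\|\le CN\max_{i\in\A_l}|\xi(x_i)|~,\qquad\xi\in\Ran\Pi_l~.
\end{equation}

At $z=0$ this gives $\rank\Pi_l\le|\A_l|$ for all $l$. For $l=1$ the reverse inequality is simple. Cutting the eigenvectors in the middles of the gaps gives $|\A_1|$ quasimodes with disjoint supports and negligible error.

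Assume now that (\ref{eq:rank}) holds for the levels $1,\dots,l$, where $l\le m$. Let $i<j$ be consecutive elements of $\A_l$, and let $I=(x_i,x_j)$. The sites $x_i,x_j$ depend on $z$, but this changes $|I|$ by at most $2n^{1-c}$. For $p\in\A_1$ with $i<p<j$, let $l(p)<l$ be the last level with $p\in\A_{l(p)}$. Set
\[\mathcal P=e^{|I|L_0}\prod_{p\in\A_1,\ i<p<j}\varsigma_{l(p)}~.\]
The tunnelling amplitude between $x_i$ and $x_j$ is $1/P_I$. We prove three estimates on it.

\medskip\noindent\emph{(i) At $z=0$, we have $|P_I(E)|\gtrsim\mathcal P$ for $|E-\lambda_1|\le\varsigma_l$.}

Let $l'\le l$, and let $\Delta$ be the distance from $\lambda_1$ to the spectrum outside $\Pi=\Pi_{l'}$. Then $\Delta\gtrsim\varsigma_{l'-1}$, where $\varsigma_0=1$. Delete from $\Lambda$ the sites $x_p$, $p\in\A_{l'}$. We claim that the resulting operator has no eigenvalue $E$ within $\Delta/N^3$ of $\lambda_1$.

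Indeed, its unit eigenvector would satisfy $(H_\Lambda-E)\xi=\sum c_p\delta_{x_p}$. By (\ref{eq:rank}) and (\ref{eq:eval}), evaluation at these sites is invertible on $\Ran\Pi$, with inverse of norm $O(N)$. Applying $\Pi$ gives $|c|\le C\Delta/N^2$. Hence $\|(1-\Pi)\xi\|\le C/N^2$. Since $\xi(x_p)=0$, (\ref{eq:eval}) gives $\|\Pi\xi\|\le C/N$, which is absurd.

By interlacing, $H_I$ has at most $\#\{p\in\A_{l'}:i<p<j\}$ eigenvalues within $\Delta/N^3$ of $\lambda_1$. Now (i) follows from (R2).

\medskip
For the other two estimates, we continue the sets $\A_{l'}$ in the phase. To each principal $\lambda$ assign the number
\[\max_{l'\le l}\ \log\Big|\sum_{p\notin\A_{l'}}\sum_{x\in\mathcal G_p}\Pi_{l'}(\lambda)(x,x)\Big|\]
if $\rank\Pi_{l'}(\lambda)=|\A_{l'}|$ for all $l'\le l$, and the number $0$ otherwise. Lemma~\ref{l:prop} applies to these functions. On a thick set, it singles out a fixed positive number of \emph{selected} eigenvalues, for which the ranks are as stated and the displayed sums are negligible. Their symmetric functions are holomorphic. At real points they satisfy (\ref{eq:eval}) for all $l'\le l$. Put $\varsigma=n^C\varsigma_l$, with $C$ from (\ref{eq:diam}).

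\medskip\noindent\emph{(ii) If $z$ is real and $\lambda$ is selected, then $|P_I(\lambda+i\varsigma)|\gtrsim1/\varsigma_l$.}

Restrict $G_\Lambda(\lambda+i\varsigma)$ to the sites $x_p$, $p\in\A_l$. By (\ref{eq:diam}) and (\ref{eq:eval}), the imaginary part of this matrix is at least $c/(N^2\varsigma)$. So its inverse has norm at most $CN^2\varsigma$. The inverse is a tridiagonal Schur complement, whose $(i,j)$ entry is $\pm1/P_I$.

\medskip\noindent\emph{(iii) For some real $z$ and some selected $\lambda$, we have $|P_I(\lambda+i\varsigma)|\lesssim\mathcal P\exp(-n^{1-C\epsilon})$.}

Let $\Psi$ and $\rho$ describe the final thick set; we may take $\rho\le M^{-4A}$. Restrict to $z=te$, where $e=\nabla f/|\nabla f|$. For real $t$ we have $F_0(te)-F_0(0)=(|\nabla f|+o(1))t$.

Let $I'$ be one of the middle thirds chosen above which lies between $\mathcal G_i$ and $\mathcal G_j$. Let $\nu(t,E)$ be the number of eigenvalues of $H_{I'}$ below $E$. For small $\epsilon$,
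\[\N(E-\rho^2)-\rho^2\le\nu(t,E)/|I'|\le\N(E+\rho^2)+\rho^2~.\]
This follows by cutting $I'$ into blocks of length $\rho^{-3}$, smoothing the counting function, and using the Diophantine condition. Since $\N'(E_0)>0$, the sum $\nu(t)$ of $\nu(t,\lambda)$ over the selected $\lambda$ increases by at least $c\rho|I'|$ between $t\approx0$ and $t\approx\rho/8$. We look for a place where this increase can be detected.

The Riesz measure $\omega$ of $\Psi(te)$ has mass at most $Cn^{-a}$ in $|t|\le\rho/2$. Suppose that $|t|\le\rho/4$ and $\Psi(te)\le-1/\log^2n$. By the Riesz representation, there is $S\ge n^{a/2}$ such that the disc of radius $e^{-S}$ about $t$ has $\omega$-mass at least $1/(S\log^2S\,\log^3n)$. Apply Vitali's lemma and merge overlapping intervals, using the concavity of this gauge. The real points of this kind are then covered by finitely many disjoint intervals, of lengths $e^{-S_h}$, with
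\begin{equation}\label{eq:holes}
S_h\ge n^{a}~,\qquad\sum_h\frac1{S_h\log^2S_h}\le n^{-a}~.
\end{equation}

The selected eigenvalues hardly change across such an interval. To see this, let $\phi$ be one of their elementary symmetric functions, and let $\delta=e^{-S}$ with $S\ge n^a$. The function
\[\max\Big(\log|\phi(t+\delta)-\phi(t)|+2S\Psi(te)+2S\Psi((t+\delta)e),\ -S\Big)\]
extends to a subharmonic function in $|t|<\rho-\delta$. It is at most $C+4Sn^{-a}$, and at most $-S/2$ for $|t|\le n^{-C}$. By the three-circles theorem, it is at most $-cS/\log n$ for $|t|\le\rho/4$. So the selected eigenvalues at the two ends of the $h$-th interval agree within $\exp(-cS_h/\log n)$.

If $\nu$ increases by $q_h$ across the $h$-th interval, then at its end at least $q_h/K$ eigenvalues of $H_{I'}$ are within $\exp(-cS_h/\log n)$ of one selected $\lambda$. If $\nu$ changes outside these intervals, then a selected $\lambda$ is itself an eigenvalue of $H_{I'}$ at some point. If it does not, then $\sum q_h\ge c\rho|I'|$, and (\ref{eq:holes}) forces $q_hS_h\ge\rho n^{1+a}$ for some $h$.

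In all cases we find a real point, a selected $\lambda$, and $q$ eigenvalues of $H_{I'}$ within $e^{-S}$ of $\lambda$, where
\begin{equation}\label{eq:gain}
qS\ge\rho\,n^{1+a}~,\qquad n^a\le S\le n^{1-a}~.
\end{equation}
Here we have decreased $S$ if necessary.

These eigenvalues yield quasimodes of $H_I$ supported in $I'$. If $q\ge8$, take the combinations of the eigenvectors which vanish at both end sites of $I'$; this costs two dimensions. If $q<8$, then $S\ge n^{1-C\epsilon}$, and $\mathcal W$ contains end segments of $I'$ of length about $S/C$. As $\Phi\ge-n^{-a}$ at $\lambda$, they are regular at all the energies within $e^{-S}$ of $\lambda$. So each of the eigenvectors is $O(e^{-cS})$ at the ends of $I'$. In both cases we get a space of $Ce^{-cS}$-quasimodes of dimension at least $cq$.

For $l'<l$, take also the vectors of $\Ran\Pi_{l'}(\lambda)$ which vanish at all the sites $x_p\notin I$, $p\in\A_{l'}$, and restrict them to $I$. By (\ref{eq:diam}) and (\ref{eq:eval}), they form a space of $n^C\varsigma_{l'}$-quasimodes of $H_I$, of dimension $\#\{p\in\A_{l'}:i<p<j\}$. These vectors are controlled by their values at the sites $x_p$, where the previous quasimodes vanish. So the dimensions add, at the cost of a factor $n^C$ in the errors.

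By (\ref{eq:factors}), (\ref{eq:up}) and (\ref{eq:lip}),
\[|P_I(\lambda+i\varsigma)|\lesssim\mathcal P\exp\left(CN\rho\log n-cqS\right)~.\]
By (\ref{eq:gain}), the second term in the exponent dominates. This proves (iii).

\paragraph{Conclusion} By (ii) and (iii), $1/(\mathcal P\varsigma_l)\lesssim\exp(-n^{1-C\epsilon})$. The left-hand side does not depend on $\epsilon$, so it is negligible.

Return to $z=0$. For real $|E-\lambda_1|\le\varsigma_l$, let $\Sigma(E)$ be the Schur complement of $H_\Lambda-E$ on the sites $x_i$, $i\in\A_l$. It is well defined by the proof of (i). It is tridiagonal, and its diagonal entries have derivative at most $-1$. By (i), its off-diagonal entries are at most $\eta\varsigma_l$ for some negligible $\eta$. We enlarge $\eta$ so that the eigenvalues belonging to $\Pi_{l+1}$ are within $\eta\varsigma_l$ of $\lambda_1$.

Let $i\in\A_{l+1}$. Some unit eigenvector $\xi\in\Ran\Pi_{l+1}$, with eigenvalue $E_i$, has $|\xi(x_i)|\gtrsim1$. Its restriction to our sites is annihilated by $\Sigma(E_i)$. Hence $|\Sigma_{ii}(E_i)|\lesssim\eta\varsigma_l$.

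Put $\Delta=\sqrt\eta\,\varsigma_l$. As $E$ goes from $\lambda_1-\Delta$ to $\lambda_1+\Delta$, each entry $\Sigma_{ii}$ with $i\in\A_{l+1}$ passes from above $\Delta/2$ to below $-\Delta/2$. All the other diagonal entries decrease by at least $2\Delta$, and the off-diagonal entries are $o(\Delta)$. So the number of negative eigenvalues of $\Sigma$ increases by at least $|\A_{l+1}|$. This increase is the number of eigenvalues of $H_\Lambda$ in the interval, and all of these belong to $\Pi_{l+1}$.

Thus $\rank\Pi_{l+1}\ge|\A_{l+1}|$, which completes the induction. This proves (\ref{eq:goal}), and with it Theorem~\ref{thm}. \qed

\end{document}
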